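\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Diff}{Diff}

\title{Spheres and connected sums in non-Weinstein Liouville geometry\\
via interpolation and branched corrugations}
\author{Claude}
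\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $[-1,1]\times S^{2n-1}$ is a Liouville domain for every $n\geq 3$, although it is not one for $n=2$. As far as we know, these are the first Liouville domains $[-1,1]\times M$ with $M$ simply connected. It follows that in dimensions at least six, an interior connected sum of Liouville domains is again a Liouville domain, and that a closed symplectic manifold can be a connected sum in which both summands carry positive volume. The proof starts from a linear interpolation along the Hopf circles and uses the expansion in the interpolation direction to gain one complex dimension at a time. The cost is a sequence of branched covers, which can be chosen so that they do not change the sphere.
\end{abstract}

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}

A basic existence problem in symplectic topology asks which compact manifolds are {\em Liouville domains}, that is, carry an exact symplectic form whose Liouville vector field points outward along the boundary. In dimension $2n\geq 6$, an almost complex manifold built from handles of index at most $n$ is always one, and is even Weinstein \cite{ce}. Eliashberg and Murphy \cite{em} removed the bound on the index for cobordisms with an overtwisted concave end, but such an end cannot be filled. For domains, handles of high index remain poorly understood. The extreme case is index $2n-1$, which is forced as soon as the boundary is disconnected.

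The study of this case has centered on the question of which closed manifolds $M$ make $[-1,1]\times M$ a Liouville domain. McDuff \cite{mcduff} found the first examples beyond the annulus, in dimension $4$. Geiges \cite{geiges1,geiges2} found more in dimensions $4$ and $6$, and Mitsumatsu \cite{mitsumatsu} traced the $4$-dimensional ones to Anosov flows. This was developed further in \cite{hoz1,hoz} and extended to a large class of taut foliations (see \cite{massoni}). In arbitrary dimension, Massot, Niederkr\"uger and Wendl \cite{mnw} obtained examples on solvmanifolds coming from number fields. In all of these constructions $M$ is aspherical, and the form is built from the geometry of an infinite fundamental group.

The first manifold to test is therefore the sphere, and the evidence there has been negative. McDuff \cite{mcduff} showed that a connected Liouville domain having the standard contact sphere as a boundary component has no other boundary component. Since $S^3$ has only one tight contact structure \cite{eliash}, the shell $[-1,1]\times S^3$ is not a Liouville domain. We settle the question in all the remaining dimensions.

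\begin{theorem}\label{main}
(Spherical shells) The manifold $[-1,1]\times S^{2n-1}$, with its standard smooth structure, admits the structure of a Liouville domain if and only if $n\neq 2$.
\end{theorem}

The shell is the neck of a connected sum, so the theorem has consequences for arbitrary Liouville domains.

\begin{corollary}\label{sums}
(Connected sums) Let $W_1$ and $W_2$ be connected Liouville domains of dimension $2n\geq 6$. Then the interior connected sums $W_1\# W_2$ and $W_1\#(S^1\times S^{2n-1})$, as well as the complement of an open ball in the interior of $W_1$, admit structures of Liouville domains.
\end{corollary}

By the work of Taubes \cite{taubes}, a closed symplectic $4$-manifold is never a connected sum of two manifolds which both have a class of positive square. The analogous statement fails in every higher dimension.

\begin{corollary}\label{closed}
For every $n\geq 3$ there is a closed symplectic $2n$-manifold $(N,\omega)$ with a decomposition $N=N_-\# N_+$ such that the components $c_\pm\in H^2(N_\pm;\R)$ of $[\omega]$ satisfy $c_-^n>0$ and $c_+^n>0$.
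\end{corollary}

\vskip0.3cm
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Assumptions:} Forms and maps are $C^\infty$, and subspaces of $\C^n$ are complex linear. We fix $n\geq 2$ and write $I=[-1,1]$, with coordinate $s$, and $\Sp\subset\C^n$ for the unit sphere. We also fix an arbitrary sequence of integers $a_1,a_2,\ldots\geq 5$. A particular sequence is chosen only in Section~\ref{s:spheres}.}}
\vskip0.3cm

The sphere enters through a description that hides its simplicity. To a finite list $\cH=(\ell_1,\dots,\ell_N)$ of non-zero linear forms on $\C^n$ we associate the iterated cyclic branched cover
$$M_\cH=\{(z,w)\in \Sp\times\C^N \ :\ w_i^{a_i}=\ell_i(z) \text{ for } 1\leq i\leq N\}.$$
The list is {\em in general position} if any $n$ or fewer of its members are linearly independent. In that case $M_\cH$ is a smooth manifold, the link of a Brieskorn--Hamm singularity \cite{hamm2}. Most of the paper is the proof of the following statement.

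\begin{theorem}\label{covers}
(Branched covers) There is a list $\cH$ in general position such that $I\times M_\cH$ admits the structure of a Liouville domain.
\end{theorem}

For suitable exponents, $M_\cH$ is a Seifert homology sphere when $n=2$ and the standard sphere when $n\geq 3$. This is the only point at which dimension four behaves differently.

Our setting resembles that of Hozoori \cite{hoz}, who treats a Liouville form on $I\times M$ as an interpolation along the lines $I\times\{x\}$ and shows that its geometry is governed by expansion along these lines. In \cite{hoz} the expansion comes from a hyperbolic flow on $M$. We have no such flow, but convexity at the two ends forces expansion along the lines, and we use it as a source of positivity. Let $\alpha_0$ be the standard contact form on $\Sp$. The linear interpolation
$$\beta_0=\tfrac{1-s}{2}(-\alpha_0)+\tfrac{1+s}{2}\alpha_0=s\alpha_0$$
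is degenerate, but it is Liouville on $I\times(\Sp\cap P)$ for each complex line $P$. We pass from subspaces $P$ of dimension $k$ to subspaces of dimension $k+1$, swept out by pencils of the former. The new condition is positivity of a curvature. The expansion along the lines $I\times\{x\}$ shows that a positive function can be written as a sum of Poisson brackets (Lemma~\ref{expansion}). Each bracket can then be added to the curvature by a rapidly oscillating form, which is single-valued on a cover branched along many nearby hyperplanes (Lemma~\ref{corrugation}).

\begin{remark}
Several ingredients are adapted from elsewhere. The compactified description of the ends is Giroux's \cite{giroux}. Non-degeneracy as positivity of curvature is the principle behind fat bundles and contact fiber bundles \cite{fat,lerman}. Producing curvature from a bracket is the mechanism of Bourgeois' contact structures \cite{bourgeois}, and paying for it with genus is familiar from the Milnor--Wood inequality \cite{wood}. Adding one term at a time on successively smaller scales follows Nash \cite{nash}. Lifting symplectic forms to branched covers goes back to Gromov \cite{gromov}, and our condition on the branch locus is the normal crossings condition of \cite{tmz}. Proposition~\ref{sphere} is a form of the periodicity of cyclic branched covers \cite{dk}.
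\end{remark}

\textbf{Organization of the paper:} Section~\ref{s:elements} sets up the Liouville condition and the multivalued forms we work with. Section~\ref{s:curvature} contains the expansion and corrugation lemmas, and Section~\ref{s:flag} carries out the induction on $k$. We deduce Theorem~\ref{covers} in Section~\ref{s:lift}, and Theorem~\ref{main} and its corollaries in Section~\ref{s:spheres}. Section~\ref{s:questions} lists what remains open.

\section{Elements from Liouville geometry and branched covers}\label{s:elements}

We first express the Liouville condition, including convexity of the boundary, as a single open condition on a compact manifold.

\subsection{Interpolation on a compact interval}

Let $M$ be a closed oriented $(2n-1)$-manifold. On $I\times M$ put
$$u=1-s^2,\qquad U=u\,\partial_s,\qquad \eta=du/u.$$
Let $\cT=\R U\oplus TM$ be the vector bundle whose sections are the vector fields tangent to the boundary. As a section of $\cT$, the field $U$ has no zeros. Every smooth form on $I\times M$ defines a smooth form on $\cT$. So does $\eta$, since $\eta(U)=-2s$ and $\eta|_{TM}=0$. For $j\in\Z$ we set
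$$D_j\theta=d\theta-j\,\eta\wedge\theta,\qquad D=D_1.$$
Then $D_j^2=0$ and $D_{i+j}(\theta\wedge\theta')=D_i\theta\wedge\theta'+(-1)^{\deg\theta}\theta\wedge D_j\theta'$.

\begin{lemma}\label{ideal}
Let $\beta$ be a smooth $1$-form on $I\times M$ such that $D\beta$ is non-degenerate on $\cT$. For small $\epsilon>0$, the form $\beta/u$ makes $[-1+\epsilon,1-\epsilon]\times M$ a Liouville domain.
\end{lemma}

\begin{proof}
In the interior, $d(\beta/u)=D\beta/u$ is symplectic. Its Liouville vector field $Y$ solves $\iota_YD\beta=\beta$, so it is a smooth section of $\cT$. At $s=\pm1$ we have $\iota_Ud\beta=0$ and $\beta(U)=0$. Hence $\iota_UD\beta=2s\beta$ and $Y=U/2s$ there. Near the boundary, the coefficient of $U$ in $Y$ therefore has the sign of $s$.
\end{proof}

\subsection{Positivity and curvature}

A real $2$-form $\omega$ is {\em positive} on a complex vector space $E$ of dimension $m$ if $\omega^m$ defines the complex orientation of $E$. No taming condition is implied. Every form is positive on the zero space. For a complex-valued covector $\phi$ we write
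$$\nu(\phi)=\tfrac i2\,\phi\wedge\bar\phi=\re\phi\wedge\im\phi.$$
If $\ell\neq0$ is a complex linear form on $E$, then
\begin{equation}\label{pfaff}
(\omega+t\nu(\ell))^m=\omega^m+mt\,\nu(\ell)\wedge\omega^{m-1}.
\end{equation}
So if $\omega$ is positive on $E$ and on $\ker\ell$, then $\omega+t\nu(\ell)$ is positive on $E$ for all $t\geq0$.

Now let $V\subset E$ be a complex hyperplane on which $\omega$ is positive, and let $m=\dim V$. The $\omega$-orthogonal complement $H$ of $V$ in $E$ is the {\em horizontal plane}. The {\em curvature} $R$ is $\omega|_H$, regarded as a $2$-form on the complex line $E/V\simeq H$. Thus $\omega$ is positive on $E$ exactly when $R>0$. The trace of a $2$-form $\theta$ is defined by
$$(\tr_V\theta)\,\omega^m=m\,\theta\wedge\omega^{m-1}\quad\text{on } V.$$

\begin{lemma}\label{curvature}
Let $\xi_1,\xi_2$ be a basis of the real covectors on $E$ vanishing on $V$, and let $e_1,e_2$ be the dual basis of $H$. For any real covectors $\phi_1,\phi_2$, put $\theta=\phi_1\wedge\xi_1+\phi_2\wedge\xi_2$. The curvature of $\omega+\theta$ is
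$$R+\big[\theta(e_1,e_2)-\tr_V(\phi_1\wedge\phi_2)\big]\,\xi_1\wedge\xi_2 .$$
\end{lemma}

\begin{proof}
The curvature is determined by $\omega^{m+1}=(m+1)R\wedge\omega^m$, and $\theta|_V=0$. Expand $(\omega+\theta)^{m+1}$, using
$$\theta\wedge\omega^m=\theta(e_1,e_2)\,\xi_1\wedge\xi_2\wedge\omega^m,\qquad \theta^2=-2\,\phi_1\wedge\phi_2\wedge\xi_1\wedge\xi_2,\qquad\theta^3=0.\qedhere$$
\end{proof}

\subsection{Branched forms}

Let $W=I\times\Sp$, and for a subspace $E\subset\C^n$ let $W_E=I\times(\Sp\cap E)$. At a point $(s,z)$ we identify the fiber $\R U\oplus T_z\Sp$ of $\cT$ with $\C^n$ by sending $U$ to $z$. If $z\in E$, the corresponding bundle of $W_E$ has fiber $E$. Under this identification, the differential of a ratio of linear forms is complex linear. For a linear form $\ell$, the covectors $d\ell$ and $\ell$ differ only in their value on $U$, by $\ell(z)$. In particular, they agree along $\{\ell=0\}$.

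Let $\cH$ be any list, not necessarily in general position. The space $X=I\times M_\cH$ is a compact, possibly singular, subset of $W\times\C^N$, and the projection $p:X\to W$ has finite fibers. We say that a point of $X$ lies {\em over} $z\in\Sp$ if it projects into $I\times\{z\}$. The {\em strata} of $\cH$ are the intersections of the hyperplanes $\ker\ell_i$, including $\C^n$ itself.

\begin{definition}
A {\em branched form} (or function) for $\cH$ is a germ along $X$ of a form (or function) on $W\times\C^N$ which is locally a pullback from $W$.

A branched $1$-form $\beta$ gives at each $y\in X$ a $2$-form $D\beta(y)$ on $\cT_{p(y)}=\C^n$. A subspace $E$ is {\em $\beta$-positive} if $D\beta(y)$ is positive on $E$ for every $y\in p^{-1}(W_E)$.
\end{definition}

Positivity is measured downstairs, so the ramification and the singularities of $X$ play no role in it. Away from $\{\ell_i=0\}$ we regard $w_i$ as a branched function, namely the $a_i$-th root of $\ell_i$ nearest to $w_i$.

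\begin{lemma}\label{branched}
(1) Every open cover of $X$ has a subordinate finite family of branched functions $\rho_j$ with $\sum\rho_j^2=1$.

(2) A branched form remains one when new members are appended to $\cH$, and it has the same positive subspaces.

(3) A branched form $\beta$ remains one when the members of $\cH$ are perturbed slightly. If a compact family of subspaces is $\beta$-positive, then it and all nearby subspaces are $\beta$-positive after a small enough perturbation.
\end{lemma}

\begin{proof}
Let $(x,w)\in X$, and choose a small ball $B'\subset\C^N$ about $w$ whose closure contains no other point of the fiber over $x$. For a small neighborhood $B$ of $x$, the set $X$ misses $B\times\partial B'$. A bump function supported in $B$, pulled back to $B\times B'$ and extended by zero, is then branched. Normalizing finitely many such functions gives (1). For (2), pull back by the projection which forgets the new coordinates. For (3), the perturbed space $X$ lies in any prescribed neighborhood of the original one, and positivity is an open condition.
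\end{proof}

\section{Curvature from expansion}\label{s:curvature}

In this section we show that the curvature of a pencil of positive subspaces can be made positive by enlarging $\cH$.

\subsection{The pencils}

Consider the flag $A_j=\{z_{j+1}=\dots=z_n=0\}$, $0\leq j\leq n$. Let $\cP_k$ be the family of $k$-dimensional subspaces containing $A_{k-1}$. So $\cP_1$ consists of all lines, and $\cP_n=\{\C^n\}$. For any subspace $T$, the family $\{T\cap P:P\in\cP_k\}$ is compact. Indeed, it consists of the subspaces of $T$ containing $T\cap A_{k-1}$ as a hyperplane, and possibly $T\cap A_{k-1}$ itself.

Fix $1\leq k<n$ and write $z'=(z_k,\dots,z_n)$. We put
$$P_z=A_{k-1}+\C z\in\cP_k\quad (z\notin A_{k-1}),\qquad Q_z=A_k+\C z\in\cP_{k+1}\quad(z\notin A_k).$$
A branched $1$-form is {\em semibasic} if it vanishes over a neighborhood of $\Sp\cap A_{k-1}$ and annihilates $P_z$ at all points over each $z\notin A_{k-1}$. Such a form restricts to zero on $W_P$ for $P\in\cP_k$. Adding it to $\beta$ therefore does not change the restriction of $D\beta$ to any $W_P$.

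For the rest of this section we fix a branched $1$-form $\beta$, with $\omega=D\beta$, a closed set $C\subset\Sp$ containing $\Sp\cap A_k$, and a subspace $T$ such that
\begin{equation}\label{standing}
T\cap A_k\neq T\cap A_{k-1},\qquad\text{and}\qquad T\cap P \text{ is $\beta$-positive for all } P\in\cP_k .
\end{equation}
For $z\in T\setminus A_k$, the space $V_z=T\cap P_z$ is then a hyperplane in $E_z=T\cap Q_z$, and $E_z/V_z=Q_z/P_z$. The dimension $m\geq1$ of $V_z$ does not depend on $z$. At points over such $z$, we let $R_T$ be the curvature of $\omega$ for the pair $V_z\subset E_z$, and for real branched functions $f,g$ we set
$$\{f,g\}=\tr_{V_z}(Df\wedge Dg).$$
This bracket is unchanged when a semibasic form is added to $\beta$.

A {\em small ball} will mean a coordinate ball or half-ball $B\subset W$ whose closure misses $I\times C$, and on whose closure some coordinate $z_j$ with $j>k$ has no zero. Small balls cover $W\setminus(I\times C)$.

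\subsection{Expansion in the interpolation direction}

On a closed symplectic manifold, Poisson brackets have mean zero. Here the two ends of each line $I\times\{z\}$ remove that constraint.

\begin{lemma}\label{expansion}
Let $\chi:\Sp\to[0,1]$ vanish near $C$. There are finitely many pairs $(f_i,g_i)$ of branched functions, each pair supported over a compact subset of a small ball, such that over $T\setminus A_k$ the sum $\sum\{f_i,g_i\}$ is non-negative, and is positive wherever $\chi>0$.
\end{lemma}

\begin{proof}
The form $\iota_U\omega=\iota_Ud\beta+2s\beta+\beta(\partial_s)\,du$ is a smooth branched $1$-form in the ordinary sense. Put
$$\gamma=\chi\,h\;\iota_U\omega,\qquad h(s)=\sinh(Ls),$$
for a large constant $L$. We compute on $W_V$, for $V=V_z$. Since $D\omega=0$,
$$m\,D_2\gamma\wedge\omega^{m-1}=D_{m+1}\big(\chi h\,\iota_U\omega^m\big)=\mathcal L_{\chi hU}\,\omega^m-(m+1)\,\chi h\,\eta(U)\,\omega^m .$$
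Write $\omega^m=e^{b}\,(ds/u)\wedge\mathrm{vol}$, where $\mathrm{vol}$ is the round volume form of $\Sp\cap V$. The function $b$ is smooth up to $s=\pm1$, and $U$ preserves $(ds/u)\wedge\mathrm{vol}$. As $\chi$ does not depend on $s$, we get
$$\tr_V(D_2\gamma)=\chi\,\Big[u\,\big(L\cosh (Ls)+(\partial_sb)\sinh (Ls)\big)+2(m+1)\,s\sinh (Ls)\Big].$$
Choose $L$ larger than the maximum of $|\partial_s b|$ over $T\cap\operatorname{supp}\chi$. The first term in the square bracket is then positive for $|s|<1$, the second is positive for $s\neq0$, and neither is ever negative.

It remains to write $D_2\gamma$ as a sum of terms $Df\wedge Dg$. Choose branched functions $\rho$, each supported over a small ball, whose squares sum to $1$ on the support of $\gamma$. In coordinates $x_j$ on one of these balls, write $\gamma=\sum\gamma_jdx_j$. Then
$$\rho^2\gamma_j\,dx_j=f_+^2\,dx_j-f_-^2\,dx_j,\qquad f_\pm=\rho\,(\gamma_j\pm1)/2,$$
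and $D_2(f^2dx_j)=2\,Df\wedge D(fx_j)$ for any function $f$.
\end{proof}

\subsection{Branched corrugations}

To turn a bracket into curvature, we need two closed $1$-forms with small support whose wedge product has non-zero integral. They exist only after branching. The following model is uniform in the orders of branching, which is why the exponents $a_i$ can be arbitrary.

Let $\xi$ be the coordinate on $\C$. Fix a real function $\vartheta$ supported in $\{|\xi|<1\}$ whose translates by $\Z+i\Z$ sum to $1$.

\begin{lemma}\label{model}
For $\kappa=(\kappa_1,\kappa_2)\in[\frac15,\frac25]^2$ there are a complex $1$-form $\sigma^0_\kappa$, compactly supported in $\{|\xi|<\frac12\}\setminus\{0,\frac14\}$, and a real $1$-form $c_\kappa$, supported in $\{|\xi|<1\}$, such that the multivalued form
$$\sigma_\kappa=\xi^{\kappa_1}(\xi-\tfrac14)^{\kappa_2}\,\sigma_\kappa^0$$
satisfies $d\sigma_\kappa=0$ and $dc_\kappa=\vartheta\,\nu(d\xi)-\nu(\sigma_\kappa)$. The forms $\sigma_\kappa$ and $c_\kappa$ are bounded uniformly in $\kappa$.
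\end{lemma}

\begin{proof}
Start with the closed multivalued form $\tau=\xi^{\kappa_1-1}(\xi-\frac14)^{\kappa_2-1}d\xi$. Its monodromy is unitary, so $\nu(\tau)$ is single-valued. Since $\kappa_1,\kappa_2>0$ and $\kappa_1+\kappa_2<1$, we have $0<\int_\C\nu(\tau)<\infty$.

Integrating series term by term gives primitives of $\tau$, with the same monodromy as $\tau$, near $0$, near $\frac14$ and on $\{|\xi|>\frac14\}$. They are $O(|\xi|^{\kappa_1})$, $O(|\xi-\frac14|^{\kappa_2})$ and $O(|\xi|^{\kappa_1+\kappa_2-1})$ at $0$, $\frac14$ and $\infty$, respectively. Multiply them by fixed cut-off functions with disjoint supports, equal to $1$ near $0$, near $\frac14$ and on $\{|\xi|\geq\frac25\}$, and let $\Psi$ be the sum.

The form $\sigma=\tau-d\Psi$ is closed, and has the required support and monodromy. Moreover,
$$\sigma\wedge\bar\sigma-\tau\wedge\bar\tau=d\big(\bar\Psi\tau-\Psi\bar\tau+\Psi\, d\bar\Psi\big).$$
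The primitive on the right is single-valued. By the estimates above, its integrals over circles shrinking to $0$, $\frac14$ and $\infty$ tend to zero. Hence $\int\nu(\sigma)=\int\nu(\tau)>0$. Let $\sigma_\kappa$ be the positive multiple of $\sigma$ with $\int\nu(\sigma_\kappa)=1$. Since $\int\vartheta\,\nu(d\xi)=1$, the compactly supported Poincar\'e lemma provides $c_\kappa$. All these choices are continuous in $\kappa$, which gives the bounds.
\end{proof}

\begin{lemma}\label{corrugation}
(Corrugation) Let $f,g$ be branched functions supported over a compact subset of a small ball $B$. Let $z_j$, $j>k$, have no zero on $\bar B$, and write $\zeta=z_k/z_j=x_1+ix_2$. Given $\epsilon>0$, we can append finitely many forms $z_k-tz_j$ to $\cH$ and add to $\beta$ a semibasic form supported over $B$, so that $R_T$ changes by
$$\big(-\{f,g\}+e\big)\,dx_1\wedge dx_2,\qquad\text{where } |e|<\epsilon .$$
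\end{lemma}

\begin{proof}
The kernel of $d\zeta$ on $Q_z$ is $P_z$. So over $W_T\cap B$, the covectors $dx_1,dx_2$ have a dual basis $e_1,e_2$ in the horizontal plane of $V_z\subset E_z$. By Lemma~\ref{branched}(1), we can extend the functions
$$f^{(i)}=Df(e_i),\qquad g^{(i)}=Dg(e_i),\qquad v=-\{f,g\}$$
from the points over $W_T$ to branched functions compactly supported over $B$. These are now fixed. Let $\delta>0$ be small. The constants in the estimates below do not depend on $\delta$.

Let $t=t_1+it_2$ range over the points of $\delta(\Z+i\Z)$ within distance $\delta$ of $\zeta(B)$, and put $\xi_t=(\zeta-t)/\delta$. For each $t$, append to $\cH$ the two forms
$$z_k-tz_j=\delta z_j\,\xi_t,\qquad z_k-(t+\tfrac\delta4)z_j=\delta z_j\,(\xi_t-\tfrac14).$$
Let $w,w'$ be the new coordinates and $a,a'\geq5$ their exponents. Choose integers $r,r'$ with $\kappa=(r/a,r'/a')\in[\frac15,\frac25]^2$. As $B$ is simply connected, we may fix roots of $\delta z_j$ on it. Then
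$$\big(w/(\delta z_j)^{1/a}\big)^{r}\,\big(w'/(\delta z_j)^{1/a'}\big)^{r'}$$
is a single-valued branch of $\xi_t^{\kappa_1}(\xi_t-\frac14)^{\kappa_2}$ on the new cover over $B$. Since $\sigma_\kappa$ vanishes near $0$ and $\frac14$, this makes
$$\sigma_t=\delta\,\xi_t^*\sigma_\kappa$$
a closed branched form over $B$. The forms $\sigma_t$ are $O(1)$, and they are supported in the disjoint sets $\{|\zeta-t|<\delta/2\}$. The form $c=\sum_t\delta^2\xi_t^*c_\kappa$, where $\kappa$ depends on $t$, is $O(\delta)$ and satisfies
$$dc=dx_1\wedge dx_2-\sum_t\nu(\sigma_t)=(1-\lambda)\,dx_1\wedge dx_2 .$$
The last equality defines the bounded function $\lambda$.

Put $f_t=f-\sum_if^{(i)}(x_i-t_i)$ and $g_t=g-\sum_ig^{(i)}(x_i-t_i)$. We add to $\beta$ the semibasic form
$$\Gamma=\sum_t\big(f_t\re\sigma_t+g_t\im\sigma_t\big)+v\,c=\Gamma_1\,dx_1+\Gamma_2\,dx_2 .$$
At points over $W_T$ in the support of $\sigma_t$, we have
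$$Df_t(e_i)=O(\delta),\qquad Df_t|_{V_z}=Df|_{V_z}+O(\delta),$$
and the same holds for $g_t$. Since $\sigma_t$ is closed, the first estimate gives
$$D\Gamma(e_1,e_2)=v\,(1-\lambda)+O(\delta).$$
The coefficients of $\sigma_t$ and $c$ are locally functions of $\zeta$, so their derivatives along $V_z$ vanish. The second estimate therefore gives
$$\tr_{V_z}(D\Gamma_1\wedge D\Gamma_2)=\lambda\,\{f,g\}+O(\delta).$$
Now $D\Gamma=D\Gamma_1\wedge dx_1+D\Gamma_2\wedge dx_2$. By Lemma~\ref{curvature}, the coefficient of $dx_1\wedge dx_2$ in $R_T$ changes by
$$-\{f,g\}(1-\lambda)-\lambda\{f,g\}+O(\delta)=-\{f,g\}+O(\delta).\qedhere$$
\end{proof}

\begin{proposition}\label{gain}
Let $Z\subset(\Sp\cap T)\setminus C$ be compact, and suppose that $R_T>0$ over $(\Sp\cap T)\setminus(C\cup Z)$. After appending to $\cH$ finitely many linear forms in $z'$, and adding to $\beta$ a semibasic form which vanishes over a neighborhood of $C$, we have $R_T>0$ over all of $(\Sp\cap T)\setminus C$.
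\end{proposition}

\begin{proof}
Apply Lemma~\ref{expansion} with $\chi=1$ on $Z$. Let $\mu$ be the positive $2$-form on $Q_z/P_z$ pulled back from the Fubini--Study form by $z\mapsto[z']$. For a large constant $K$,
\begin{equation}\label{target}
R_T+K\sum\{f_i,g_i\}\,\mu>0\quad\text{over }(\Sp\cap T)\setminus C .
\end{equation}
On the small ball carrying $(f_i,g_i)$ we have $\mu=h_i\,dx_1\wedge dx_2$ on $Q_z/P_z$, where $h_i$ is a positive function of $[z']$. It is constant along $V_z$, so $\{h_if_i,g_i\}=h_i\{f_i,g_i\}$.

Apply Lemma~\ref{corrugation} to the pairs $(-Kh_if_i,g_i)$, one after another. Neither \eqref{standing} nor the brackets are affected along the way. The final curvature differs from the left side of \eqref{target} by an arbitrarily small error. This error is supported over the closures of the balls, a fixed compact set disjoint from $I\times C$.
\end{proof}

\section{Interpolation along a flag}\label{s:flag}

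We now run the induction. The branch locus must be symplectic in the end, so we keep track of the strata as well.

Call $\cH$ {\em generic} if $\ell_i=\sum_{j\geq k_i}c_{ij}z_j$ for some indices $k_i$, and the coefficients $c_{ij}$ that appear are algebraically independent over $\mathbb Q$. We call $k_i$ the {\em level} of $\ell_i$.

\begin{proposition}\label{flag}
For each $1\leq k\leq n$ there are a generic list $\cH$ and a branched $1$-form $\beta$ with the following property.

\medskip
$(*_k)$ \ $T\cap P$ is $\beta$-positive for every stratum $T$ and every $P\in\cP_k\cup\{A_0,\dots,A_{k-1}\}$.
\end{proposition}

\begin{proof}
For $k=1$, take the empty list and $\beta_0=s\alpha_0$, where $\alpha_0=\im\sum\bar z_jdz_j$. The line through $z$ has the oriented basis $(U,iz)$, and $D\beta_0(U,iz)=u+2s^2>0$.

Assume $(*_k)$ for some $k<n$. Until Step 4, ``stratum'' means a stratum of the list given by $(*_k)$, even though the list will grow.

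Let $\cE$ be the family of those subspaces $E=T\cap Q$, with $T$ a stratum and $Q\in\cP_{k+1}$, for which $E+A_{k-1}=Q$. Every other $T\cap Q$ is equal to $T\cap P$ for some $P\in\cP_k$, so it is already positive. The family $\cE$ is compact. Indeed, a stratum $T$ contributes only if $T\cap A_k\neq T\cap A_{k-1}$, and it then contributes all its subspaces containing $T\cap A_k$ as a hyperplane.

Call $z\in\Sp$ {\em good} if, at every point over $z$, the form $\omega=D\beta$ is positive on every $E\in\cE$ containing $z$. By compactness, the good points form an open set. If $z\in E\setminus A_{k-1}$, then $E\cap P_z$ is a positive hyperplane of $E$. Positivity on $E$ then means that the corresponding curvature $R_E$ is positive. We will make every point good while retaining $(*_k)$.

\medskip
{\em Step 1: points of $A_{k-1}$.} There is nothing to do if $k=1$. Otherwise put
$$r=|z'|^2,\qquad\gamma=\tfrac12\im\sum_{j\geq k}\bar z_jdz_j,\qquad\Omega=\sum_{j\geq k}\nu(z_j).$$
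Consider a point over $z\in A_{k-1}$ and a subspace $E\in\cE$ containing $z$. The top power of $(\omega+K\Omega)|_E$ is quadratic in $K$. Its leading coefficient is positive, because $\omega$ is positive on the codimension two subspace $E\cap A_{k-1}=T\cap A_{k-1}$. By compactness we can fix $K$ such that $\omega+K\Omega$ is positive on $E$ in all these cases.

For small $\epsilon>0$, choose a function $g(r)$ supported in $[0,\epsilon]$ such that
$$g=Kr\text{ near }0,\qquad 0\leq g\leq Kr,\qquad-\epsilon\leq g'\leq K.$$
Add $(g(r)/r)\,\gamma$ to $\beta$. Over $A_{k-1}$ this changes $\omega$ to $\omega+K\Omega$, so the points of $\Sp\cap A_{k-1}$ become good.

We check that $(*_k)$ survives. The added form restricts to zero on $W_{A_{k-1}}$. Let $F=T\cap P$ with $P\in\cP_k$. On $F$, the vector $z'$ stays in a complex line. So over $W_F$ the new $2$-form restricts on $F$ to
$$\omega+g'(r)\,\Omega+O(K\sqrt\epsilon),$$
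and it is unchanged where $r\geq\epsilon$. At points with $r=0$, the form $\omega+t\Omega$ is positive on $F$ for $0\leq t\leq K$ by \eqref{pfaff}, since $F$ and $F\cap A_{k-1}$ are positive. By compactness of the family of subspaces $F$, the new form is positive on all of them once $\epsilon$ is small.

\medskip
All further changes of $\beta$ will be semibasic, so they preserve $(*_k)$. We treat the subspace $A_k$ first, and then the strata not contained in $A_k$, in order of increasing dimension. Let $T$ be the subspace being treated. Let $C$ be the intersection of $\Sp$ with the union of $A_{k-1}$ and the subspaces already treated. Inductively, the points of $C$ are good. The points of $\Sp\cap T$ which are not good thus form a compact set $Z$ disjoint from $C$. We make $\Sp\cap T$ good by a change which vanishes near $C$. There are two cases.

\medskip
{\em Step 2: the case $T=A_k$ or $T\cap A_k=T\cap A_{k-1}$.} Here $T+A_{k-1}$ contains no member of $\cP_{k+1}$, and hence no member of $\cE$. Let $\phi$ run over a basis of the linear forms vanishing on $T+A_{k-1}$. Away from $A_{k-1}$, put
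$$\theta=|z'|^{-4}\sum_\phi\sum_{j\geq k}\im\big(\bar\phi\,\bar z_j\,(z_j\,d\phi-\phi\,dz_j)\big).$$
This form annihilates $P_z$. Along $W_T$ it vanishes, and $D\theta=2|z'|^{-2}\sum_\phi\nu(\phi)$ there.

Choose $\chi:\Sp\to[0,1]$ vanishing near $C$ and equal to $1$ on $Z$, and add $K\chi\theta$ to $\beta$. Over $z\in T\setminus A_{k-1}$, each $R_E$ increases by $K\chi$ times a positive form, since $E\not\subset T+A_{k-1}$. For $K$ large, every point of $\Sp\cap T$ is good.

\medskip
{\em Step 3: the remaining case.} Now $T$ is a stratum satisfying \eqref{standing}, and $C\supset\Sp\cap A_k$. Let $z\in(\Sp\cap T)\setminus C$. Every stratum through $z$ contains $T$, since otherwise its intersection with $T$ would be a smaller stratum through $z$. The only member of $\cP_{k+1}$ through $z$ is $Q_z$. Therefore each $E\in\cE$ through $z$ satisfies
$$E_z\subset E\subset Q_z,\qquad\text{where } E_z=T\cap Q_z\in\cE .$$

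Apply Proposition~\ref{gain}. Afterwards $R_T>0$ over $(\Sp\cap T)\setminus C$. Points of $\Sp\cap T$ may still fail to be good, because of the larger subspaces $E$. They form a compact set $Z'$ disjoint from $C$. Choose $\chi:\Sp\to[0,1]$ vanishing near $C$ and equal to $1$ on $Z'$.

We now make the horizontal plane $H$ of $V_z\subset E_z$ orthogonal to all of $P_z$. Work locally, with $x_1,x_2$ and $e_1,e_2\in H$ as in Lemma~\ref{corrugation}. The covector $\omega(e_i,\cdot)|_{P_z}$ vanishes on $V_z=T\cap P_z$, so it extends to a covector on $\C^n$ vanishing on $T$. Hence there are local functions $G_i$ which vanish on $W_T$ and satisfy $dG_i|_{P_z}=\omega(e_i,\cdot)|_{P_z}$ along $W_T$. Patch the forms $G_1dx_1+G_2dx_2$ by a branched partition of unity, multiply by $\chi$, and add the result to $\beta$. The added form is semibasic.

The local forms vanish along $W_T$, so derivatives of the cut-off functions do not contribute there. At points over $z\in T$, the form $\omega$ is thus unchanged on $P_z$ and on $H$, while its mixed part on $H\times P_z$ is multiplied by $1-\chi$. Each $E$ as above splits as $H\oplus(E\cap P_z)$. By Lemma~\ref{curvature}, $R_E-R_T$ is a homogeneous quadratic function of the mixed part. The new curvature is therefore
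$$(1-\chi)^2R_E+\big(1-(1-\chi)^2\big)R_T .$$
Over $Z'$ it equals $R_T>0$. Elsewhere it is a convex combination of positive forms. So all of $\Sp\cap T$ is good.

\medskip
{\em Step 4: the new strata.} The last stratum treated is $\C^n$, so every point is now good. Thus $T\cap P$ is positive for each old stratum $T$ and each
$$P\in\mathcal F=\cP_{k+1}\cup\cP_k\cup\{A_0,\dots,A_{k-1}\}.$$
The appended forms are linear in $z'$. By Lemma~\ref{branched}(3), we may perturb them among such forms so that the list becomes generic. Their kernels contain $A_{k-1}$, and $\mathcal F$ is closed under intersection with hyperplanes containing $A_{k-1}$. Hence $T\cap P$ is positive for every stratum $T$ of the enlarged list and every $P\in\mathcal F$. As $A_k\in\cP_k$, this includes $(*_{k+1})$.
\end{proof}

\section{From branched forms to Liouville domains}\label{s:lift}

Two things separate $(*_n)$ from Theorem~\ref{covers}. Many hyperplanes of the list contain the same member of the flag, so $X$ may be singular. Also, the pullback of $D\beta$ to $X$ degenerates along the ramification locus. We deal with these in turn.

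\subsection{General position}

\begin{lemma}\label{general}
There are a list $\cH$ in general position and a branched $1$-form $\beta$ such that every stratum is $\beta$-positive.
\end{lemma}

\begin{proof}
Start from $(*_n)$, which says that $T\cap A_j$ is positive for all strata $T$ and all $0\leq j\leq n$. Suppose that some member $\ell$ of the list has level $k\geq2$. Replace it by $\ell'=\ell+\epsilon z_{k-1}$, with $\epsilon$ small and transcendental over the field generated by all the coefficients. The list stays generic. We claim that $(*_n)$ still holds.

Let $F=T\cap A_j$, where $T$ is cut out by members other than $\ell$. By Lemma~\ref{branched}(3), $F$ stays positive, and it remains to consider $F\cap\ker\ell'$. If $\ell|_F\neq0$, this subspace is close to $F\cap\ker\ell$, so it is positive. Suppose that $\ell|_F=0$. The space $F$ has a basis defined over the field generated by the coefficients of the other members, and the coefficients of $\ell$ are algebraically independent over that field. Hence $z_k,\dots,z_n$ all vanish on $F$. It follows that $F\cap\ker\ell'=F\cap A_{k-2}$, which is positive by $(*_n)$. This proves the claim.

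After finitely many such replacements all levels equal $1$, and a generic list with this property is in general position.
\end{proof}

\subsection{Lifting to the cover}

\begin{proof}[Proof of Theorem~\ref{covers}]
Take $\cH$ and $\beta$ from Lemma~\ref{general}. Let $y\in X$, and let $J$ be the set of indices $i$ with $w_i(y)=0$. By general position $|J|<n$, and the functions $\ell_i$, $i\in J$, are part of a coordinate system on $W$ near $p(y)$. Replacing them by the $w_i$ gives coordinates on $X$ near $y$. So $X=I\times M_\cH$ is smooth, and we orient it by $p$. We show that
$$\tilde\beta=\beta+\tfrac\epsilon2\sum_{i=1}^N\im(\bar w_i\,dw_i)$$
satisfies $(D\tilde\beta)^n>0$ on $X$ for small $\epsilon>0$. By compactness, it suffices to do so near $y$.

Near $y$, the sum of $\beta$ and the terms with $i\notin J$ is the pullback of a form $\beta_\epsilon$ on $W$, which tends to $\beta$ as $\epsilon\to0$. For $i\in J$ put
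$$\hat w_i=dw_i-\tfrac12w_i\,\eta,\qquad\hat\ell_i=d\ell_i-\tfrac{a_i}2\,\ell_i\,\eta .$$
Direct computation gives $D\big(\tfrac12\im(\bar w_idw_i)\big)=\nu(\hat w_i)$ and $p^*\hat\ell_i=a_iw_i^{a_i-1}\hat w_i$. Consequently, $(D\tilde\beta)^n$ is a combination with positive coefficients of the forms
$$\Theta_{J'}=\bigwedge_{i\in J'}\nu(\hat w_i)\wedge p^*(D\beta_\epsilon)^{n-|J'|},\qquad J'\subset J .$$

At $p(y)$ we have $\hat\ell_i=\ell_i$ for $i\in J$, and the stratum $\bigcap_{i\in J'}\ker\ell_i$ is positive. Hence
$$\bigwedge_{i\in J'}\nu(\hat\ell_i)\wedge(D\beta_\epsilon)^{n-|J'|}>0$$
on a fixed neighborhood of $p(y)$, for all small $\epsilon$. Off the ramification locus, $\Theta_{J'}$ is a positive multiple of the pullback of this form. By continuity, $\Theta_{J'}\geq0$ near $y$.

Finally, $p$ maps $\{w_i=0:i\in J\}$ locally diffeomorphically onto $W_T$, where $T=\bigcap_{i\in J}\ker\ell_i$. So $\Theta_J>0$ at $y$ when $\epsilon=0$, and hence on a fixed neighborhood of $y$ for small $\epsilon$. Thus $(D\tilde\beta)^n>0$, and Lemma~\ref{ideal} completes the proof.
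\end{proof}

\section{Spheres and connected sums}\label{s:spheres}

It remains to choose the exponents so that the covers do not change the manifold.

\subsection{The choice of exponents}

Let $n\geq3$. The groups of homotopy spheres of dimensions $7,9,\dots,2n-1$ are finite \cite{km}. Let $q\geq4$ be a multiple of twice the order of each of them, and define
\begin{equation}\label{exponents}
a_1=1+q,\qquad a_{i+1}=1+q\,a_1\cdots a_i .
\end{equation}
These integers are at least $5$ and pairwise coprime.

\begin{proposition}\label{sphere}
With the exponents \eqref{exponents}, let $\cH$ be a list in general position on $\C^m$, where $3\leq m\leq n$. Then $M_\cH$ is diffeomorphic to $S^{2m-1}$.
\end{proposition}

\begin{proof}
We use induction on $m$, and for fixed $m$ on the length of the list. The empty list gives the sphere. Let $M$ be the manifold defined by $\ell_1,\dots,\ell_i$, and let
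$$M'=\{(x,w)\in M\times\C:\ w^a=\ell(x)\},\qquad\ell=\ell_{i+1},\quad a=a_{i+1}=1+qb,\quad b=a_1\cdots a_i .$$
The unit circle acts on $M$ by $t\cdot(z,(w_j))=(t^bz,(t^{b/a_j}w_j))$, and $\ell(t\cdot x)=t^b\ell(x)$. The branch locus $K=\{\ell=0\}\subset M$ is the manifold associated with the restrictions of $\ell_1,\dots,\ell_i$ to $\ker\ell\simeq\C^{m-1}$. These are again in general position.

Consider the map
$$M'\setminus K\to M\setminus K,\qquad(x,w)\mapsto x'=(w/|w|)^{-q}\cdot x .$$
We have $|\ell(x')|=|w|^a$ and $\arg\ell(x')=(a-qb)\arg w=\arg w$. So $x'$ determines $w$ and then $x$, and the map is a diffeomorphism. Take an equivariant tubular neighborhood $K\times D^2\subset M$ whose second coordinate is $\ell$. Its preimage in $M'$ is a copy of $K\times D^2$ with second coordinate $w$. It follows that $M'$ is obtained from $M$ by removing $K\times D^2$ and gluing it back by $G^{-q}$, where
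$$G:K\times S^1\to K\times S^1,\qquad G(x,t)=(t\cdot x,t).$$

Suppose that $m=3$. Then $K$ is the Seifert homology sphere with pairwise coprime multiplicities $a_1,\dots,a_i$ \cite{nr}, which is $S^3$ for $i\leq2$. So $G$ acts trivially on the homology of $K\times S^1$, and $M'$ is a homology sphere by the Mayer--Vietoris sequence. It is also the link of an isolated complete intersection singularity of complex dimension $3$, and such links are simply connected \cite{hamm1}. By Smale \cite{smale}, $M'$ is diffeomorphic to $S^5$.

Suppose that $m\geq4$. By induction, $K$ is diffeomorphic to $S^{2m-3}$, and $G$ is given by a loop in
$$\Diff(S^{2m-3})\simeq O(2m-2)\times\Diff_\partial(D^{2m-3}).$$
Since $\pi_1O(2m-2)=\Z/2$, the map $G^2$ is isotopic to a diffeomorphism supported in a ball of dimension $2m-2\geq6$. By Cerf \cite{cerf}, $\pi_0\Diff_\partial(D^{2m-2})$ is the group of homotopy $(2m-1)$-spheres. By the choice of $q$, the map $G^q$ is isotopic to the identity, so $M'$ is diffeomorphic to $M$.
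\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $n\geq3$, combine Theorem~\ref{covers}, for the exponents \eqref{exponents}, with Proposition~\ref{sphere}. For $n=1$, take the annulus with the form $s\alpha_0$. For $n=2$, both boundary components would be tight, hence standard \cite{eliash}, which is excluded by \cite{mcduff}.
\end{proof}

\subsection{Connected sums}

\begin{proof}[Proof of Corollary~\ref{sums}]
Attaching an oriented $1$-handle to a possibly disconnected Liouville domain gives a Liouville domain \cite{weinstein}. Let $\Sigma=I\times S^{2n-1}=D^{2n}\#D^{2n}$. Joining $W_1$ to one boundary component of $\Sigma$ by a $1$-handle gives $W_1\#D^{2n}$, the complement of a ball in $W_1$. Joining $W_2$ to the other component as well gives $W_1\#W_2$. A $1$-handle between the two boundary components of $\Sigma$ gives the complement of a ball in $S^1\times S^{2n-1}$, and joining this to $W_1$ gives $W_1\#(S^1\times S^{2n-1})$.
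\end{proof}

\begin{proof}[Proof of Corollary~\ref{closed}]
Let $\alpha$ be the Liouville form on $\Sigma$. Every closed contact manifold is the concave boundary of a compact symplectic manifold \cite{conway,lazarev}. Glue such caps $C_\pm$ to the boundary components $\partial_\pm\Sigma$ to obtain $(N,\omega)$. Then $N=N_-\#N_+$, where $N_\pm=C_\pm\cup D^{2n}$. Extend the primitive $\alpha$ arbitrarily from a collar of $\partial C_\pm$ over the ball. This extends $\omega|_{C_\pm}$ to a closed form on $N_\pm$ representing $c_\pm$. By Stokes' theorem,
$$\int_{N_\pm}c_\pm^n=\int_{C_\pm}\omega^n+\int_{\partial_\pm\Sigma}\alpha\wedge(d\alpha)^{n-1}>0.\qedhere$$
\end{proof}

\section{Questions}\label{s:questions}

We used two special features of the sphere: its flag of pencils, and its supply of branched covers diffeomorphic to itself. The general existence problem is not settled by our argument.

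\begin{question}
Is $[-1,1]\times M$ a Liouville domain for every closed almost contact manifold $M$ of dimension at least five?
\end{question}

Our form starts as a linear interpolation, but the corrugations depend on $s$ in a complicated way. We do not know whether the result can be brought back to the two-term shape studied in \cite{mnw,hoz}.

\begin{question}
For $n\geq3$, are there a positive contact form $\alpha_+$ and a negative contact form $\alpha_-$ on $S^{2n-1}$ such that $e^{-s}\alpha_-+e^s\alpha_+$ is a Liouville form on $\R\times S^{2n-1}$?
\end{question}

The skeleton of our domain separates the two boundary components, but the construction says little else about it. In dimension four, a skeleton which is a $C^1$-persistent hypersurface transverse to the kernel of the Liouville form carries an Anosov flow \cite{hoz}.

\begin{question}
For $n\geq 3$, can the skeleton of a Liouville structure on $[-1,1]\times S^{2n-1}$ be a normally hyperbolic sphere?
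\end{question}

\begin{thebibliography}{99}

\bibitem{bourgeois} Bourgeois, F. {\em Odd dimensional tori are contact manifolds.} Int. Math. Res. Not. (2002), 1571--1574.

\bibitem{cerf} Cerf, J. {\em La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie.} Publ. Math. IH\'ES 39 (1970), 5--173.

\bibitem{ce} Cieliebak, K., and Y. Eliashberg. {\em From Stein to Weinstein and back.} AMS Colloquium Publications 59, 2012.

\bibitem{conway} Conway, J., and J. Etnyre. {\em Contact surgery and symplectic caps.} Bull. London Math. Soc. 52 (2020), 379--394.

\bibitem{dk} Durfee, A., and L. Kauffman. {\em Periodicity of branched cyclic covers.} Math. Ann. 218 (1975), 157--174.

\bibitem{eliash} Eliashberg, Y. {\em Contact 3-manifolds twenty years since J. Martinet's work.} Ann. Inst. Fourier 42 (1992), 165--192.

\bibitem{em} Eliashberg, Y., and E. Murphy. {\em Making cobordisms symplectic.} J. Amer. Math. Soc. 36 (2023), 1--29.

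\bibitem{tmz} Farajzadeh Tehrani, M., M. McLean, and A. Zinger. {\em Normal crossings singularities for symplectic topology.} Adv. Math. 339 (2018), 672--748.

\bibitem{geiges1} Geiges, H. {\em Symplectic manifolds with disconnected boundary of contact type.} Int. Math. Res. Not. (1994), 23--30.

\bibitem{geiges2} Geiges, H. {\em Examples of symplectic 4-manifolds with disconnected boundary of contact type.} Bull. London Math. Soc. 27 (1995), 278--280.

\bibitem{giroux} Giroux, E. {\em Ideal Liouville domains, a cool gadget.} J. Symplectic Geom. 18 (2020), 769--790.

\bibitem{gromov} Gromov, M. {\em Partial differential relations.} Springer, 1986.

\bibitem{hamm1} Hamm, H. {\em Lokale topologische Eigenschaften komplexer R\"aume.} Math. Ann. 191 (1971), 235--252.

\bibitem{hamm2} Hamm, H. {\em Exotische Sph\"aren als Umgebungsr\"ander in speziellen komplexen R\"aumen.} Math. Ann. 197 (1972), 44--56.

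\bibitem{hoz} Hozoori, S. {\em Regularity and persistence in non-Weinstein Liouville geometry via hyperbolic dynamics.} arXiv:2409.15592 (2024).

\bibitem{hoz1} Hozoori, S. {\em Symplectic geometry of Anosov flows in dimension 3 and bi-contact topology.} Adv. Math. 450 (2024), 109764.

\bibitem{km} Kervaire, M., and J. Milnor. {\em Groups of homotopy spheres: I.} Ann. of Math. 77 (1963), 504--537.

\bibitem{lazarev} Lazarev, O. {\em Maximal contact and symplectic structures.} J. Topol. 13 (2020), 1058--1083.

\bibitem{lerman} Lerman, E. {\em Contact fiber bundles.} J. Geom. Phys. 49 (2004), 52--66.

\bibitem{massoni} Massoni, T. {\em Taut foliations and contact pairs in dimension three.} arXiv:2405.15635 (2024).

\bibitem{mnw} Massot, P., K. Niederkr\"uger, and C. Wendl. {\em Weak and strong fillability of higher dimensional contact manifolds.} Invent. Math. 192 (2013), 287--373.

\bibitem{mcduff} McDuff, D. {\em Symplectic manifolds with contact type boundaries.} Invent. Math. 103 (1991), 651--671.

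\bibitem{mitsumatsu} Mitsumatsu, Y. {\em Anosov flows and non-Stein symplectic manifolds.} Ann. Inst. Fourier 45 (1995), 1407--1421.

\bibitem{nash} Nash, J. {\em $C^1$ isometric imbeddings.} Ann. of Math. 60 (1954), 383--396.

\bibitem{nr} Neumann, W., and F. Raymond. {\em Seifert manifolds, plumbing, $\mu$-invariant and orientation reversing maps.} Lecture Notes in Math. 664, Springer, 1978, 163--196.

\bibitem{smale} Smale, S. {\em On the structure of 5-manifolds.} Ann. of Math. 75 (1962), 38--46.

\bibitem{taubes} Taubes, C. H. {\em The Seiberg--Witten invariants and symplectic forms.} Math. Res. Lett. 1 (1994), 809--822.

\bibitem{weinstein} Weinstein, A. {\em Contact surgery and symplectic handlebodies.} Hokkaido Math. J. 20 (1991), 241--251.

\bibitem{fat} Weinstein, A. {\em Fat bundles and symplectic manifolds.} Adv. Math. 37 (1980), 239--250.

\bibitem{wood} Wood, J. {\em Bundles with totally disconnected structure group.} Comment. Math. Helv. 46 (1971), 257--273.

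\end{thebibliography}
\end{document}
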